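# The cost of cut elimination in deep inference

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an exponential lower bound for KS, the standard cut-free deep inference system for classical propositional logic. The hard tautologies have size $O(n)$ and polynomial-size Frege proofs, but need KS proofs of size $2^{\Omega(n^{1/3})}$. The bound survives the addition of any finite set of sound linear rules. We also prove that KS with the one extra rule $a\to a\wedge a$ is polynomially equivalent to Frege. These results settle two conjectures on the complexity of deep inference. The lower bound reads formulas as electrical networks whose conductances are almost commuting operators.

## 1. Introduction

Hughes [H1] represents a proof by a coloured cograph and a skew fibration. The cograph encodes a multiplicative proof, and the fibration encodes contractions and weakenings applied inside a formula [H2, S1]. If these two kinds of reasoning may alternate freely, one obtains the system KS of Brünnler and Tiu [BT]. With cuts, both formalisms are as efficient as Frege systems. We determine whether cuts can be removed from deep inference at polynomial cost.

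### The systems

Formulas are built from literals and $\top,\bot$ by $\wedge,\vee$. A *derivation* is a sequence of formulas, each obtained from its predecessor by rewriting one subformula. A *proof* is a derivation from $\top$. Its *size* is the total number of leaves in its formulas.

KS has the following rules, where $a$ is a literal.

- Identity: $\top\to a\vee\bar a$.
- Weakening: $\bot\to a$.
- Contraction: $a\vee a\to a$.
- Switch: $A\wedge(B\vee C)\to(A\wedge B)\vee C$.
- Medial: $(A\wedge B)\vee(C\wedge D)\to(A\vee C)\wedge(B\vee D)$.

It also has *equational steps*, which replace a formula by one equal to it under associativity, commutativity, $A\wedge\top=A=A\vee\bot$, $\top\vee\top=\top$ and $\bot\wedge\bot=\bot$.

The duals of the first three rules are *cut* $a\wedge\bar a\to\bot$, *coweakening* $a\to\top$, and *cocontraction* $a\to a\wedge a$. Each of these six rules yields its version for arbitrary formulas at polynomial cost [BT, D1]. Adding the three duals to KS gives SKS, which is polynomially equivalent to Frege [BG].

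A *linear rule* is a valid implication $P\to Q$ between monotone formulas in which each variable occurs at most once on each side. For $k\ge4$, let $\mathrm{KS}_k$ consist of identity, contraction, equational steps, and all substitution instances of all linear rules with at most $k$ variables. Already $\mathrm{KS}_4$ contains KS and coweakening.

### Previous results

Bruscoli and Guglielmi [BG] asked whether cocontraction gives an exponential speed-up over KS. Das [D1] records two conjectures; see also [BGGP, S2].

1. KS does not polynomially simulate KS with cocontraction.
2. KS with cocontraction polynomially simulates Frege.

To my knowledge, no superpolynomial lower bound for KS was known. The usual hard examples are easy for it. It has polynomial-size proofs of the functional and onto pigeonhole principles [J1, D1], and quasipolynomial-size proofs of the general principle [D2]. The recent lower bounds for linear logics [AJ] do not cover it.

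For the second conjecture, the best simulation was quasipolynomial. It is due to Jeřábek [J1], building on Atserias, Galesi and Pudlák [AGP]; see also [BGGP]. Jeřábek [J2] and Buss, Kabanets, Kolokolova and Koucký [BKKK] obtained a polynomial simulation in the *dag-like* monotone sequent calculus MLK. Deep inference needs the *tree-like* calculus, for which the question remained open.

### New results

**Theorem 1.** There are a constant $c>0$ and DNF tautologies $\tau_n$ of size $O(n)$, for infinitely many $n$, such that:

(a) $\tau_n$ has a Frege proof of size $n^{O(1)}$;

(b) for every $k\ge4$, every $\mathrm{KS}_k$ proof of $\tau_n$ has size at least $\exp\big(c(n/k)^{1/3}\big)$.

**Theorem 2.** Tree-like MLK polynomially simulates Frege on monotone sequents. KS with cocontraction polynomially simulates Frege on all tautologies.

**Corollary 3.** Both conjectures hold. Cut elimination from SKS takes polynomial time if cocontraction is kept, and requires exponential size if it is not.

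The idea for Theorem 1 is to read $\vee$ as parallel connection and $\wedge$ as series connection. Linear rules never decrease effective conductance. We show that this remains almost true for operator conductances whose commutators act only far from a distinguished vector (Section 3). We then build such operators for which every $a\vee\bar a$ conducts well but $\tau_n$ hardly conducts at all (Section 4). Section 5 proves Theorem 2 and can be read independently.

## 2. The tautologies

Let $K$ be a connected two-dimensional simplicial complex, with vertex set $K_0$ of size $n$, edge set $K_1$ and triangle set $K_2$. Identify subsets of $K_i$ with $\mathbb F_2$-cochains. Let $\delta$ be the coboundary map, and put $\mathcal B=\delta(\mathbb F_2^{K_1})$.

We use the bounded-degree cosystolic expanders of Kaufman, Kazhdan and Lubotzky [KKL]; see also [EK].

**Fact A.** There are constants $d\ge2$ and $\rho>0$, and such complexes with $n$ arbitrarily large, with the following properties.

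- Each vertex lies in at most $d$ edges, and each edge lies in at most $d$ triangles.
- **(E1)** Every $\sigma\in\mathcal B$ equals $\delta J$ for some $J\subseteq K_1$ with $|J|\le|\sigma|/\rho$.
- **(E2)** Every $z\subseteq K_1$ with $\delta z=0$ and $|z|\le\rho n$ equals $\delta A$ for some $A\subseteq K_0$ with $|A|<n/3$.

Here (E1) is cocycle expansion in dimension one. Property (E2) combines the linear cosystole bound with expansion in dimension zero. In bounded degree, the weighted norms of [KKL, EK] agree with cardinality divided by $n$ up to constant factors.

Orient the simplices. The incidence numbers $[t:e],[e:v]\in\{0,\pm1\}$ satisfy $\sum_e[t:e][e:v]=0$. Fix a vertex $v_0$, and put $c_{v_0}=1$ and $c_v=0$ for $v\neq v_0$. Consider the following equations in unknowns $\theta_s\in\mathbb R/\mathbb Z$, for $s\in K_1\cup K_2$:

$$
2\theta_e-\sum_t[t:e]\theta_t=0\quad(e\in K_1),\qquad\quad
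\sum_e[e:v]\theta_e=\frac{c_v}{2}\quad(v\in K_0). \tag{1}
$$

An equation is *badly violated* if its two sides are more than $1/(4d)$ apart in $\mathbb R/\mathbb Z$.

Put $L=16d^2$. For $0\le j<L$, take a variable $x_{s,j}$, read as "$\theta_s=j/L$". Let $\tau_n$ be the disjunction of the following terms:

- **(i)** $\bigwedge_j\bar x_{s,j}$, for each $s$;
- **(ii)** $\bigwedge_i x_{s_i,j_i}$, for each equation, with unknowns $\theta_{s_1},\dots,\theta_{s_r}$, and each assignment $\theta_{s_i}=j_i/L$ that badly violates it.

Since $d$ is constant, $\tau_n$ has size $O(n)$.

**Proof of Theorem 1(a).** Suppose all terms are false. Set $\theta_s=j/L\in[0,1)$, where $j$ is least with $x_{s,j}$ true. Then no equation is badly violated. Put

$$\xi_e=\theta_e-\tfrac12\sum_t[t:e]\theta_t .$$

By the edge equation, $\xi_e$ is within $1/(8d)$ of $a_e/2$ modulo 1, for a unique $a_e\in\{0,1\}$. Also $\sum_e[e:v]\xi_e=\sum_e[e:v]\theta_e$. By the vertex equation, $\frac12(\sum_{e\ni v}a_e-c_v)$ is therefore within $\frac18+\frac1{4d}<\frac12$ of an integer. Hence

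$$\sum_{e\ni v}a_e\equiv c_v\pmod2\qquad(v\in K_0). \tag{2}$$

Summing over $v$ gives $0\equiv1$.

Each $a_e$ is a function of $O(1)$ variables. Each congruence in (2) follows from the falsity of $O(1)$ terms, so it has a constant-size derivation from their negations. Finally, (2) is a substitution instance of a Tseitin contradiction on a bounded-degree graph, and these have polynomial-size Frege refutations [U]. ∎

For the lower bound we first remove identity and contraction from proofs, by a standard rearrangement.

**Lemma 4.** Suppose $\varphi$ has a $\mathrm{KS}_k$ proof of size $S$. Then there is a derivation such that:

- its first line is a conjunction of $\top$ and at most $S$ formulas $a\vee\bar a$;
- its last line is $\varphi$ with each literal occurrence replaced by a disjunction of at most $S$ copies of that literal;
- it consists of equational steps and at most $S$ applications of linear rules with at most $k$ variables;
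- each line has at most $3S$ leaves.

*Proof.* Conjoin to each line the formulas $I=a\vee\bar a$ introduced by all later identity steps. This adds at most $S$ leaves. Replace an identity step $C[\top]\to C[I]$ by a derivation from $I\wedge C[\top]$ to $C[I]$. This uses equational steps and one switch for each disjunction above the hole of $C$.

Next, omit each contraction, and carry the uncontracted disjunction along in place of the resulting literal. Later steps remain instances of the same rules. No step copies a literal, so this adds at most $S$ further leaves to any line. ∎

## 3. Formulas as operator networks

Fix complex Hilbert spaces $\mathcal H_+\subseteq\mathcal H$, each with its own inner product, such that $\|v\|\le\|v\|_+$. Fix a vector $\Omega$ with $\|\Omega\|=\|\Omega\|_+=1$. Adjoints and the order on operators always refer to $\mathcal H$.

Let $\mathcal A$ be the algebra of bounded operators on $\mathcal H$ that restrict to bounded operators on $\mathcal H_+$. For $X\in\mathcal A$, let $\|X\|$ be the larger of its two operator norms. We measure errors by the weaker norm

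$$|X|=\sup_{0\ne v\in\mathcal H_+}\frac{\|Xv\|}{\|v\|_+},\qquad\text{which satisfies}\qquad |AXB|\le\|A\|_{\mathcal H}\,|X|\,\|B\|. \tag{3}$$

Call $X\in\mathcal A$ an *$M$-conductance* if it is self-adjoint on $\mathcal H$ and satisfies, in each of the two spaces,

$$M\operatorname{Re}\langle Xv,v\rangle\ge\max(\|v\|^2,\|Xv\|^2).$$

The *parallel sum* of Anderson and Duffin [AD] is $X:Y=(X^{-1}+Y^{-1})^{-1}$. It is the conductance of $X$ and $Y$ connected in series.

**Lemma 5.** If $X$ is an $M$-conductance, then $\|X\|\le M$, and $X^{-1}$ is an $M$-conductance. If also $Y$ is an $M'$-conductance, then $X+Y$ and $X:Y$ are $(M+M')$-conductances.

*Proof.* The norm bound follows from Cauchy–Schwarz. By the Lax–Milgram lemma, $X$ is invertible on both spaces. Substituting $X^{-1}v$ for $v$ gives the claim about $X^{-1}$. For the sum, the bound involving $\|v\|^2$ is immediate, and

$$\operatorname{Re}\langle(X+Y)v,v\rangle\ge\frac{\|Xv\|^2}{M}+\frac{\|Yv\|^2}{M'}\ge\frac{\|(X+Y)v\|^2}{M+M'}.$$

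Combining inverses and sums gives the claim about $X:Y$. ∎

Completing the square gives Dirichlet's principle on $\mathcal H$:

$$\langle(X:Y)v,v\rangle=\min_{v_1+v_2=v}\big(\langle Xv_1,v_1\rangle+\langle Yv_2,v_2\rangle\big). \tag{4}$$

The minimum is attained at $v_1=X^{-1}(X:Y)v$. In particular, the parallel sum is monotone.

An *$(M_0,\varepsilon)$-model*, where $M_0\ge2$, assigns to each literal $a$ an $M_0$-conductance $\widehat a$, so that all commutators satisfy $\big|[\widehat a,\widehat b]\big|\le\varepsilon$. Define the *value* of a formula by

$$\widehat{F\vee G}=\widehat F+\widehat G,\qquad\widehat{F\wedge G}=\widehat F:\widehat G,\qquad\widehat\bot=0,\qquad\widehat\top=\infty .$$

We use the conventions $X+\infty=\infty$, $X:\infty=X$ and $X:0=0$. Equational steps preserve values, as does the usual Boolean simplification of constants. Put $\operatorname{val}(F)=\langle\widehat F\Omega,\Omega\rangle\in[0,\infty]$.

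For the rest of this section, formulas have at most $N$ leaves, and $M=NM_0$. By Lemma 5, the value of a constant-free formula is an $M$-conductance, whatever its depth.

**Proposition 6.** If $F'$ is obtained from $F$ by a linear rule with at most $k$ variables, where $k\ge4$, then
$$\operatorname{val}(F)\le\operatorname{val}(F')+M^{11k}\varepsilon .$$

We need three lemmas. Let $F$ be constant-free. For each subformula occurrence $G$, define its *voltage* $V_G\in\mathcal A$ by $V_F=1$ and

$$V_{G_i}=V_G\ \text{ if }G=G_1\vee G_2,\qquad\quad V_{G_i}=\widehat{G_i}^{-1}\widehat G\,V_G\ \text{ if }G=G_1\wedge G_2 .$$

In the second case $V_{G_1}+V_{G_2}=V_G$.

**Lemma 7.**

(a) If disjoint subformulas $G_1,\dots,G_m$ contain all leaves of $F$, then $\widehat F=\sum_iV_{G_i}^*\widehat{G_i}V_{G_i}$.

(b) $\|V_G\|\le M$.

(c) If $F=C[G]$ and $F'=C[G']$ are constant-free, and $V$ is the voltage of $G'$ in $F'$, then $\widehat F-\widehat{F'}\le V^*(\widehat G-\widehat{G'})V$.

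*Proof.* In either inner product, the quantity $\langle\widehat GV_Gv,V_Gv\rangle$ at an internal node is the sum of the same quantities at its two children. This gives (a). All these quantities have nonnegative real part. So, in either space,

$$\|V_Gv\|^2/M\le\operatorname{Re}\langle\widehat GV_Gv,V_Gv\rangle\le\operatorname{Re}\langle\widehat Fv,v\rangle\le M\|v\|^2,$$

which gives (b).

For (c), use induction on $C$. A disjunction at the root is immediate. At a conjunction, bound $\langle\widehat Fv,v\rangle$ by (4), using the splitting $v=v_1+v_2$ that is optimal for $F'$. ∎

**Lemma 8.** If each of $Z,Z'$ is the value of a constant-free formula or the inverse of such a value, then $\big|[Z,Z']\big|\le M^{10}\varepsilon$.

*Proof.* Let $Y\in\mathcal A$. The identity $[X^{-1},Y]=-X^{-1}[X,Y]X^{-1}$ shows that, for $G=G_1\wedge G_2$,

$$[\widehat G,Y]=\sum_{i=1,2}\widehat G\,\widehat{G_i}^{-1}\,[\widehat{G_i},Y]\,\widehat{G_i}^{-1}\widehat G .$$

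By induction, $[\widehat F,Y]=\sum_aV_a^*[\widehat a,Y]V_a$, summed over the leaves $a$ of $F$. By (3) and Lemma 7(b),

$$\big|[\widehat F,Y]\big|\le M^3\max_a\big|[\widehat a,Y]\big| .$$

Replacing $\widehat F$ by its inverse costs a further factor $M^2$. Apply this once in each argument of the commutator. ∎

**Lemma 9.** Let $Z_1,\dots,Z_m$ be $M$-conductances with $\big|[Z_i,Z_j]\big|\le\eta$ for all $i,j$. Then, for $u\in\mathcal H_+$,
$$\operatorname{Re}\langle Z_1\cdots Z_mu,u\rangle\ge-m^2M^m\eta\,\|u\|_+^2 .$$

*Proof.* The positive square root of an $M$-conductance $Z$ is

$$Z^{1/2}=\frac2\pi\int_0^\infty(1+t^2Z^{-1})^{-1}\,dt .$$

In both spaces the integrand has norm at most $(1+t^2/M)^{-1}$. Hence $Z^{1/2}\in\mathcal A$ and $\|Z^{1/2}\|\le\sqrt M$.

The commutator of the integrand with $Y\in\mathcal A$ is $t^2(t^2+Z)^{-1}[Z,Y](t^2+Z)^{-1}$. Since $\|(t^2+Z)^{-1}\|\le(t^2+1/M)^{-1}$, integration gives

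$$\big|[Z^{1/2},Y]\big|\le\tfrac12\sqrt M\,\big|[Z,Y]\big| .$$

So the operators $Y_i=Z_i^{1/2}$ satisfy $\big|[Y_i,Y_j]\big|\le M\eta$. At most $m^2$ adjacent transpositions turn $Y_1^2\cdots Y_m^2$ into the positive operator $Y_1\cdots Y_mY_m\cdots Y_1$. By (3), each transposition changes the product by at most $M^m\eta$ in the norm $|\cdot|$. ∎

The next argument is an operator version of Duffin's description of conductance by extremal length [Du].

**Proof of Proposition 6.** Write $F=C[G]$ and $F'=C[G']$, where $G=P(A_1,\dots,A_k)$, $G'=Q(A_1,\dots,A_k)$, and $P\to Q$ is the rule.

*Removing constants.* If $\widehat G=0$ or $\widehat{G'}=\infty$, monotonicity gives the result. Otherwise, since the rule is valid, neither $G$ nor $G'$ simplifies to a constant. Simplify the $A_i$, absorb those that become constants into $P$ and $Q$, and simplify $P$, $Q$ and $C$. If the hole of $C$ disappears, then $\widehat F=\widehat{F'}$. So we may assume that everything is constant-free.

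Put $X_i=\widehat{A_i}$. Let $W_i$ and $V_i$ be the voltages of $A_i$ in $G$ and in $G'$, respectively. If $A_i$ is absent from one side, its voltage there is zero.

*Paths.* Define the paths of $P$ and $Q$ recursively. The only path of the $i$th variable is $\{i\}$. A path of a disjunction is a path of either disjunct. A path of a conjunction is the union of a path of each conjunct. The paths are exactly the minimal satisfying sets. By validity, each path $\alpha$ of $P$ therefore contains a path $\alpha'$ of $Q$. By the definition of voltage,

$$\sum_{i\in\alpha'}V_i=1 .$$

Define operators $\pi_\alpha$ by recursion on $P$, identifying its subformulas with their instances in $G$.

- For a variable, $\pi_{\{i\}}=1$.
- For $P_1\wedge P_2$, put $\pi_{\alpha_1\cup\alpha_2}=\pi_{\alpha_1}\pi_{\alpha_2}$.
- For $P_1\vee P_2$, multiply the operator of each path of $P_j$ on the right by $\widehat{P_j}(\widehat{P_1}+\widehat{P_2})^{-1}$.

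Induction on $P$ gives, with no use of commutativity,

$$\sum_\alpha\pi_\alpha=1,\qquad\quad\sum_{\alpha\ni i}\pi_\alpha\widehat G=X_iW_i .$$

Consequently

$$\sum_iV_i^*X_iW_i=\widehat G+E,\qquad\text{where}\quad E=\sum_\alpha\ \sum_{i\in\alpha\setminus\alpha'}V_i^*\pi_\alpha\widehat G .$$

*The estimate.* By Lemma 7(a),

$$0\le\sum_i(V_i-W_i)^*X_i(V_i-W_i)=\widehat{G'}-\widehat G-(E+E^*).$$

The sum $E$ has at most $k2^k$ nonzero terms. Each is a product of at most $4k$ values of subformulas and inverses of such values. Lemmas 8 and 9 give

$$\langle(\widehat G-\widehat{G'})u,u\rangle\le32k^32^kM^{4k+10}\varepsilon\,\|u\|_+^2 .$$

Apply this to $u=V\Omega$, with $V$ as in Lemma 7(c). By Lemma 7(b), $\|u\|_+\le M$. Finally, $32k^32^kM^{4k+12}\le M^{11k}$ for $M\ge2$ and $k\ge4$. ∎

## 4. A model in which $\tau_n$ is nearly false

Put $R=\rho^2n/4$. Throughout, $n$ is large in terms of $d$ and $\rho$.

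### Unitaries that solve the equations locally

The sign construction below is related to Grigoriev's degree lower bound for Tseitin formulas [G].

For each $\sigma\in\mathcal B$, fix $J(\sigma)$ as in (E1). For a cocycle $z\subseteq K_1$, put $h(z)=1$ if $z=\delta A$ for some $A$ with $|A|<n/3$ and $v_0\in A$. Otherwise put $h(z)=0$. For cocycles $z,z'$ we have

$$h(z+z')\equiv h(z)+h(z')\pmod 2\qquad\text{if }|z|,\ |z'|,\ |z+z'|\le\rho n. \tag{5}$$

Indeed, the sum of the three vertex sets given by (E2) has zero coboundary and fewer than $n$ elements. Since $K$ is connected, that sum is empty.

For $q\in\mathbb Z^{K_2}$, let $\bar q$ be its reduction modulo 2. Let $\mathcal H$ have orthonormal basis $\{\mathbf e_q:\bar q\in\mathcal B\}$, and let $\Omega=\mathbf e_0$.

For a triangle $t$, let $b_t\in\mathbb Z^{K_2}$ be twice the $t$th unit vector. For an edge $e$, let $b_e=([t:e])_t$. All these vectors have $\ell_1$-norm at most $d$. Define unitaries

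$$U_t\mathbf e_q=\mathbf e_{q+b_t},\qquad\quad U_e\mathbf e_q=(-1)^{h(J(\bar q)+e+J(\bar q+\delta e))}\,\mathbf e_{q+b_e}.$$

The unitary $U_s$ plays the role of $e^{2\pi i\theta_s}$.

**Lemma 10.** Let $\sigma\in\mathcal B$ with $|\sigma|\le R$, and let $Y$ be a set of at most $d$ edges. Let $\mathcal H(\sigma,Y)$ be the closed span of the $\mathbf e_q$ with $\bar q=\sigma+\delta\chi$ for some $\chi\subseteq Y$.

This subspace is invariant under $U_s^{\pm1}$ for $s\in Y\cup K_2$, and these operators commute on it. They also satisfy on it

$$U_e^2\prod_tU_t^{-[t:e]}=1\quad\text{for }e\in Y,\qquad\quad\prod_{e\ni v}U_e^{[e:v]}=(-1)^{c_v}\quad\text{if }\delta v\subseteq Y.$$

*Proof.* Invariance is clear. For $\chi\subseteq Y$, consider the cocycle

$$z(\chi)=J(\sigma)+\chi+J(\sigma+\delta\chi).$$

Each $z(\chi)$, and each sum $z(\chi)+z(\chi')$, has size at most $2(R+d^2)/\rho+d\le\rho n$. So (5) applies to them.

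Let $\bar q=\sigma+\delta\chi$ and $e\in Y$. On $\mathbf e_q$, both $U_e$ and $U_e^{-1}$ produce the sign

$$(-1)^{h(z(\chi)+z(\chi+e))}=(-1)^{h(z(\chi))+h(z(\chi+e))}.$$

Now apply any word in the operators $U_s^{\pm1}$, $s\in Y\cup K_2$. The signs telescope to $(-1)^{h(z(\chi)+z(\chi+\psi))}$, where $\psi$ is the set of edges that occur an odd number of times in the word. Neither this sign nor the total shift depends on the order of the word. This proves commutativity.

Both products in the statement have total shift zero. For the first, $\psi=\emptyset$, so the sign is $1$. For the second, $\psi=\delta v$ and $z(\chi)+z(\chi+\delta v)=\delta v$, and $h(\delta v)=c_v$. ∎

### The conductances

Let $D\ge1$ be a real parameter. Define

$$H_{s,j}=\tfrac12\big(e^{-2\pi ij/L}U_s+e^{2\pi ij/L}U_s^{-1}\big)-\cos\frac{2\pi}L,$$

$$\widehat{x_{s,j}}=\exp(DH_{s,j}),\qquad\quad\widehat{\bar x_{s,j}}=\exp(-DH_{s,j}).$$

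Since $p+p^{-1}\ge2$ for $p>0$, every literal $a$ satisfies

$$\widehat{a\vee\bar a}\ge2. \tag{6}$$

Let $\kappa>0$ be the smaller of $\cos\frac\pi L-\cos\frac{2\pi}L$ and $\cos\frac{2\pi}L-\cos\frac{4\pi}L$.

**Lemma 11.** Every term $F$ of $\tau_n$ has $\operatorname{val}(F)\le e^{-\kappa D}$.

*Proof.* Let $Y$ be the set of edges mentioned in $F$. The subspace $\mathcal H(0,Y)$ contains $\Omega$, and the relevant unitaries commute on it. By the spectral theorem, we may treat them as scalars $e^{2\pi i\theta_s}$. A parallel sum of positive scalars is at most their minimum. So it suffices to find, at each point of the joint spectrum, a literal of $F$ with value at most $e^{-\kappa D}$.

For a term of type (i), some $j/L$ is within $1/(2L)$ of $\theta_s$. Then $H_{s,j}\ge\kappa$.

For a term of type (ii), Lemma 10 says that the $\theta_{s_i}$ satisfy its equation exactly. The absolute values of the coefficients sum to at most $2d$. If every $j_i/L$ were within $2/L$ of $\theta_{s_i}$, the violation would be at most $4d/L=1/(4d)$, which is not bad. So some distance exceeds $2/L$, and then $H_{s_i,j_i}\le-\kappa$. ∎

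### The second norm

We conjugate by exponential weights, as in the method of Combes and Thomas [CT]. Put $\gamma=1/(2dD)$, and define $\mathcal H_+$ by

$$\Big\|\sum_qv_q\mathbf e_q\Big\|_+^2=\sum_q|v_q|^2\prod_{t\in K_2}\cosh(2\gamma q_t).$$

Then $\|v\|\le\|v\|_+$ and $\|\Omega\|_+=1$.

**Lemma 12.** The literal values form an $(M_0,\varepsilon)$-model, with
$$M_0=2e^{3D},\qquad\quad\varepsilon=2M_0^2\exp\Big(-\frac{R}{8d^2D^2}\Big).$$

*Proof.* For $y\in\{\pm\gamma\}^{K_2}$, define a bounded map $\Phi_y:\mathcal H_+\to\mathcal H$ by $\Phi_y\mathbf e_q=e^{y\cdot q}\mathbf e_q$. Averaging uniformly over $y$, we have

$$\langle u,v\rangle_+=\mathbb E_y\langle\Phi_yu,\Phi_yv\rangle .$$

Also $\Phi_yU_s=e^\lambda U_s\Phi_y$, where $\lambda=y\cdot b_s$ satisfies $|\lambda|\le1/(2D)$. Thus $U_s^{\pm1}\in\mathcal A$, and so every literal value lies in $\mathcal A$.

For $p=\exp(\pm DH_{s,j})$, we get $\Phi_yp=p_y\Phi_y$, where $p_y$ is obtained from $p$ by replacing $U_s$ with $e^\lambda U_s$. The operator $p_y$ is normal on $\mathcal H$. Its spectral values have the form

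$$\zeta=\exp\Big(\pm D\big(\cosh\lambda\cos\phi+i\sinh\lambda\sin\phi-\cos\tfrac{2\pi}L\big)\Big),\qquad\phi\in\mathbb R.$$

Hence $e^{-3D}\le|\zeta|\le e^{3D}$ and $|\arg\zeta|\le D\sinh|\lambda|\le1$. So $\operatorname{Re}\zeta\ge|\zeta|/2$, and $M_0\operatorname{Re}\zeta\ge\max(1,|\zeta|^2)$. It follows that

$$M_0\operatorname{Re}\langle\Phi_ypv,\Phi_yv\rangle\ge\max\big(\|\Phi_yv\|^2,\|\Phi_ypv\|^2\big).$$

Averaging over $y$ gives the conductance inequalities in $\mathcal H_+$. The same calculation with $\lambda=0$ gives them in $\mathcal H$.

By Lemma 10, the commutator of two literal values annihilates every $\mathbf e_q$ with $|\bar q|\le R$. Every other $q$ has more than $R$ nonzero coordinates, so its weight is at least $\cosh(2\gamma)^R\ge e^{\gamma^2R}$. The component of $v$ on these $q$ therefore has norm at most $e^{-\gamma^2R/2}\|v\|_+$. The commutator has norm at most $2M_0^2$ on $\mathcal H$, which gives the stated $\varepsilon$. ∎

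**Proof of Theorem 1(b).** Let $S$ be the size of a $\mathrm{KS}_k$ proof of $\tau_n$, and put

$$D=\Big(\frac R{600\,d^2k}\Big)^{1/3}.$$

We show that $S>e^{\kappa D/3}$, which proves the theorem. If $D<1$, this holds because $S\ge2$ and $\kappa\le2$. So let $D\ge1$, and suppose that $S\le e^{\kappa D/3}$.

Evaluate the derivation of Lemma 4 in our model. By (6), its first line has $\operatorname{val}\ge2/S$. By monotonicity and homogeneity, the value of its last line is at most $S\,\widehat{\tau_n}$. Since $\tau_n$ has at most $S$ terms, Lemma 11 shows that the last line has $\operatorname{val}\le S^2e^{-\kappa D}\le1/S$.

Proposition 6, with $M=3SM_0$, now gives

$$\frac2S\le\frac1S+S\,M^{11k}\varepsilon .$$

We have $S\le e^D$, and so $M\le e^{6D}$. Therefore

$$1\le S^2M^{11k}\varepsilon\le\exp\Big(70kD-\frac R{8d^2D^2}\Big)=e^{-5kD},$$

a contradiction. ∎

## 5. Polynomial cut elimination with cocontraction

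The method of [AGP] replaces negation by monotone threshold formulas. It needs short monotone proofs of the properties of those formulas. We obtain such proofs for $n$ inputs from proofs for $O(n^{2/3})$ inputs, at polynomial cost. This recursion shrinks the number of inputs fast enough to stay polynomial even when proofs cannot be shared.

**Fact B** ([J2] with [BKKK]). There are monotone formulas $\Theta_j(x_1,\dots,x_m)$, expressing that at least $j$ inputs are true, and Frege proofs of

$$\Theta_0,\qquad\neg\Theta_{m+1},\qquad\Theta_j[x_i:=\bot]\to\Theta_{j+1}[x_i:=\top],$$

all constructible in time $m^{O(1)}$.

We take $\Theta_j=\top$ for $j\le0$ and $\Theta_j=\bot$ for $j>m$.

Let $\mathcal L_m$ be the set of valid sequents $\Theta_j(u)\vdash\Theta_l(v)$, where $u$ and $v$ are lists of length at most $m$. Each list consists of constants and variables, with no variable repeated within it.

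These sequents have Frege proofs constructible in time $m^{O(1)}$. Indeed, by changing inputs one at a time, Fact B yields proofs that $\Theta_j$ agrees with Buss's counting formulas [B]. Each sequent then becomes an elementary inequality between counts.

### Trees

We use decision trees in the style of Pudlák and Buss [PB]. The *basic sequents* are

$$\vdash\top,\qquad\bot\vdash,\qquad A\vdash A,\qquad A_1\wedge A_2\vdash A_i,\qquad A_i\vdash A_1\vee A_2,$$
$$A_1,A_2\vdash A_1\wedge A_2,\qquad A_1\vee A_2\vdash A_1,A_2 .$$

A *tree* for $\Gamma\vdash\Delta$ starts from the answers that all of $\Gamma$ is true and all of $\Delta$ is false. Each node asks for the truth value of a monotone formula. Each branch must *close*, meaning that its answers falsify a basic sequent. In a tree *over $\mathcal L_r$*, a branch may also close by falsifying a substitution instance of a member of $\mathcal L_r$.

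The *cost* of a tree is the larger of its number of leaves and the size of its largest formula. Queries are cuts, so a tree of cost $s$ that uses no $\mathcal L_r$ gives a tree-like MLK proof of size $s^{O(1)}$.

We often use the following principle.

**(M)** Suppose $F(A_1,\dots,A_m)$ is answered true and $F(B_1,\dots,B_m)$ false. Descend through $F$, keeping a subformula that is true on the $A$ side and false on the $B$ side. This takes $O(|F|)$ branches. Each branch closes or finds an $i$ with $A_i$ true and $B_i$ false.

Thus we may replace arguments of $F$ by their consequences at polynomial cost. Below, such constructions are nested only to constant depth.

**Lemma 13.** Let $n=a^3$, $w=a^2$ and $r=2w+1$. There are monotone formulas $P_0,\dots,P_{n+1}$ in $x_1,\dots,x_n$ such that the sequents

$$\vdash P_0,\qquad P_{n+1}\vdash,\qquad P_k[x_i:=\bot]\vdash P_{k+1}[x_i:=\top]$$

have trees over $\mathcal L_r$ of cost $n^{O(1)}$.

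*Proof.* The construction is in the spirit of Leighton's columnsort [L]. Arrange the variables in $a$ rows of length $w$, and put $Y_{b,j}=\Theta_j(\text{row }b)$ for $1\le j\le w$. For $1\le s\le a$, let *column $s$* be the list of the $w$ formulas $Y_{b,s+ua}$ with $1\le b\le a$ and $0\le u<a$. Define

$$Z_{(t-1)a+s}=\Theta_t(\text{column }s)\qquad(1\le t\le w).$$

Put $Z_p=\top$ for $p\le0$ and $Z_p=\bot$ for $p>n$. Finally, let

$$P_k=\Theta_{w+1}(Z_{k-w},\dots,Z_{k+w}).$$

These formulas have polynomial size. The first two sequents follow from $\mathcal L_r$, because $P_0$ has $w+1$ arguments $\top$ and $P_{n+1}$ has $w+1$ arguments $\bot$.

*The $Z_p$ are nearly sorted.* We claim that there are polynomial trees for

$$Z_p\vdash Z_{p'}\qquad(p'\le p-w). \tag{7}$$

Apart from trivial cases, (7) has the form $\Theta_t(\text{column }s)\vdash\Theta_{t'}(\text{column }s')$ with $t'\le t-a$. In column $s$, replace the $a$ entries with $u=0$ by $\top$. Replace each other entry $Y_{b,s+ua}$ by $Y_{b,s'+(u-1)a}$, which follows from it by $\mathcal L_r$. Principle (M) justifies these replacements. The new list consists of $a$ copies of $\top$ and distinct entries of column $s'$. One more instance of $\mathcal L_r$ proves (7).

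*Flips propagate.* Fix $i$. Write $F^0$ and $F^1$ for $F[x_i:=\bot]$ and $F[x_i:=\top]$. By (M), $F^0\vdash F^1$ always has a polynomial tree. Say that $F$ *flips* on a branch if $F^0$ is answered false and $F^1$ true.

Suppose an entry of a list $A$ of length at most $r$ flips. Then on that branch we can derive, for any $j$,

$$\Theta_j(A)^0\vdash\Theta_{j+1}(A)^1. \tag{8}$$

To do so, replace the flipping entry by $\bot$, using (M). Then use $\mathcal L_r$ to change it to $\top$ and raise the threshold. Finally use (M) to pass to $A^1$.

Now ask $\Theta_j(A)^0$ for $j=1,2,\dots$ until the first false answer. By (8), the branch either closes or finds a formula $\Theta_j(A)$ that flips.

The variable $x_i$ flips. Applying this procedure to its row finds a flipping $Y_{b,j}$. Applying it to the column of $Y_{b,j}$ finds a flipping $Z_p$. There are polynomially many outcomes.

*Closing the branches.* We start from $P_k^0$ true and $P_{k+1}^1$ false, and find a flipping $Z_p$. There are three cases.

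- If $p\le k-w$, then (7) makes $Z_k^0,\dots,Z_{k+w}^0$ false. By (M) and $\mathcal L_r$, this contradicts $P_k^0$.
- If $p\ge k+w+1$, then (7) makes $Z_{k+1-w}^1,\dots,Z_{k+1}^1$ true. By (M) and $\mathcal L_r$, this gives $P_{k+1}^1$.
- Otherwise $Z_p$ belongs to $A=(Z_{k-w+1},\dots,Z_{k+w})$. By $\mathcal L_r$ and (8),
$$P_k^0\vdash\Theta_w(A)^0\vdash\Theta_{w+1}(A)^1\vdash P_{k+1}^1 .$$

In each case the branch closes. ∎

The next lemma is the argument of [AGP], applied to the formulas $P_k$.

**Lemma 14.** Let $n$ and $r$ be as in Lemma 13, and let $A,B$ be monotone formulas in $x_1,\dots,x_n$. A Frege proof of $A\to B$ of size $s$ yields a tree for $A\vdash B$ over $\mathcal L_r$ of cost $(s+n)^{O(1)}$.

*Proof.* We may assume that the Frege proof uses only $\wedge,\vee,\neg$, constants and the variables $x_i$. Ask $P_0,P_1,\dots$ to find $k$ with $P_k$ true and $P_{k+1}$ false. Put $y_i=P_k[x_i:=\bot]$.

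A branch on which $x_i$ and $y_i$ get the same answer closes at polynomial cost. If both are false, (M) contradicts the truth of $P_k$. If both are true, Lemma 13 gives $P_{k+1}[x_i:=\top]$, and (M) then gives $P_{k+1}$.

For any formula $G$, let $G^+$ and $G^-$ be the negation normal forms of $G$ and $\neg G$, with each $\neg x_i$ replaced by $y_i$. Suppose $G^+$ and $G^-$ get the same answer. Descending through $G$ closes the branch or finds a pair $x_i,y_i$ with the same answer. So such a branch also closes at polynomial cost.

Ask $G^+$ for the lines $G$ of the Frege proof, in order, until the first false answer. If there is none, then $A^-\vee B$ is true. Since $B$ is false and $A^+=A$ is true, the branch closes.

Otherwise we have an inference with true premises and a false conclusion. Ask $G^+$ and $G^-$ for the constantly many $G$ that instantiate subformulas of its rule schema. If every pair got opposite answers and no basic sequent were falsified, the answers would respect the truth tables. That would contradict the soundness of the rule. So every branch closes. ∎

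**Proof of Theorem 2.** Let $\lambda(m)$ be the least bound such that every member of $\mathcal L_m$ has a tree of that cost using only basic sequents. It is finite, since one can ask all subformulas.

A member of $\mathcal L_m$ has at most $2m$ variables and a Frege proof of size $m^{O(1)}$. Apply Lemma 14 with $a=\lceil(2m)^{1/3}\rceil$. For large $m$ we have $r\le m^{3/4}$. Replace each leaf that uses $\mathcal L_r$ by a substitution instance of a tree of cost at most $\lambda(r)$. This multiplies the number of leaves, and the formula sizes, by $O(\lambda(r))$. Hence, for a constant $C$ and all large $m$,

$$\lambda(m)\le m^C\,\lambda(\lfloor m^{3/4}\rfloor).$$

The exponents form a geometric series, so $\lambda(m)=O(m^{4C})$. The time needed to construct the trees obeys a recurrence of the same form.

Now apply Lemma 14 to any Frege proof of a monotone implication, and eliminate $\mathcal L_r$ in the same way. This proves the statement about tree-like MLK.

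Next, a tree for $\Gamma\vdash\Delta$ gives a polynomial-size derivation from $\bigwedge\Gamma$ to $\bigvee\Delta$ in KS with cocontraction and coweakening, as in [J1]. The leaves need only weakening, coweakening and equational steps. At a node asking $F$, the subtrees give derivations $G\to F\vee H$ and $G\wedge F\to H$. Combine them as

$$G\to G\wedge G\to G\wedge(F\vee H)\to(G\wedge F)\vee H\to H\vee H\to H .$$

Each subderivation is used once, and all contexts have polynomial size.

Finally, let $\varphi$ be a tautology in negation normal form with a given Frege proof. Replace each $\bar x_i$ by a fresh variable $x_i'$ to obtain a monotone formula $\varphi'$. By monotonicity we get a Frege proof, only polynomially larger, of

$$\bigwedge_i(x_i\vee x_i')\to\varphi'.$$

Translate it into a derivation as above, substitute $\bar x_i$ for $x_i'$, and obtain the first line by identity steps. Coweakening can be eliminated from the resulting proof in polynomial time [D1]. ∎

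## 6. Remarks

The model of Section 4 shows where cut and cocontraction get their power. A cut discards $a\wedge\bar a$, whose conductance is not small where $\widehat a$ is close to 1. A cocontraction halves the conductance of a literal, and repeated halvings can cover the exponential gap in Lemma 11. So the method gives no lower bound for Frege systems. By Theorem 2, a superpolynomial lower bound for KS with cocontraction is equivalent to one for Frege.

I do not know whether the exponent $1/3$ can be improved, or whether KS polynomially simulates dag-like resolution.
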